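\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbp}{\mathbb{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\eps}{\epsilon}
\newcommand{\opa}{\mathsf{a}}
\newcommand{\opb}{\mathsf{b}}

\title[Thin monodromy and cyclic symmetry]{Cyclic symmetry and the thinness of the Dwork monodromy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

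\begin{document}
\begin{abstract}
We prove that the rank $n$ monodromy group of the Dwork family of Calabi--Yau hypersurfaces is thin for every $n\geq 4$. More generally, for $3\leq n\leq p\leq\infty$ we consider the hypergeometric group attached to $(1-t)^n$ and to the $q$-binomial polynomial at $q=e^{2\pi i/p}$. We show that it is discrete and, modulo scalars, a free product of two cyclic groups. The proof uses the totally positive, cyclically symmetric point of $\Gr(n,p)$. We also prove a product theorem for hypergeometric groups. It gives thinness for the mirror family of every Calabi--Yau complete intersection of even degrees in projective space, in dimension at least three.
\end{abstract}
\maketitle

\section*{Introduction}
Let $f$ and $g$ be coprime polynomials of degree $n$ with constant term $1$. Their companion matrices generate the {\sl hypergeometric group} $\Gamma(f,g)$, the monodromy group of a differential equation of type ${}_nF_{n-1}$. Beukers and Heckman computed its Zariski closure \cite{BH}. When $\Gamma(f,g)\subset\GL_n(\bbz)$, one calls it {\sl arithmetic} if it has finite index in the integer points of this closure, and {\sl thin} otherwise.

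The best known example is
\[
f=(1-t)^n,\qquad g=1+t+\cdots+t^n .
\]
Up to finite index, this is the monodromy group of the Dwork family
$x_0^{n+1}+\cdots+x_n^{n+1}=(n+1)\psi\, x_0\cdots x_n$, acting on the rank $n$ piece of its middle cohomology. The family is central to mirror symmetry, and its monodromy enters the proof of the Sato--Tate conjecture \cite{HST}. Whether the group is thin is a test case for Sarnak's problem of deciding which hypergeometric groups are thin \cite{Sarnak,FMS}.

Brav and Thomas proved thinness when $n=4$, for this group and six others with $f=(1-t)^4$ \cite{BT}. The remaining seven such groups are arithmetic \cite{SV,Singh}. Filip and Fougeron \cite{FF} and Filip \cite{Filip} placed the thin examples in infinite families of discrete subgroups of $\Sp_4(\bbr)$. Bajpai, Dona, and Nitsche used computer searches to find thin examples with $n\leq 6$, among them the Dwork group for $n=6$ \cite{BDN,BN}. For unbounded $n$, the thin examples known to us are those of Fuchs, Meiri, and Sarnak \cite{FMS}, whose Zariski closures have real rank one.

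\medskip

This paper treats all $n$. Its starting point is Fraser's study of cyclic symmetry loci \cite{Fraser}. Fraser models an orbifold point of order $p$ by Karp's totally positive, cyclically symmetric configuration of $p$ vectors \cite{Karp}. The linear relations among these vectors have ratios of positive Pl\"ucker coordinates as their coefficients, and they lead to his {\sl higher orbifold Ptolemy polynomial}
\[
g_{n,p}(t)=\sum_{a=0}^n {n\brack a}_q t^a,\qquad q=e^{2\pi i/p}.
\]
The Dwork polynomial is $g_{n,n+1}$. We apply the same model to the orbifold point of the hypergeometric equation, where the local monodromy is the cyclic shift.

First, we show that $\Gamma((1-t)^n,g_{n,p})$ is discrete, and projectively a free product of two cyclic groups, whenever $3\leq n\leq p\leq\infty$ (cf.~Theorem~\ref{thm:main}). In particular the Dwork group is thin for all $n\geq4$. The case $n=4$ of this family is the one treated in \cite{FF}.

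Second, we give a way to multiply hypergeometric groups (cf.~Theorem~\ref{thm:product}). We call a pair $(f,g)$ {\sl convex} if, with suitable signs, its group preserves a convex cone. A coprime product of two or more convex pairs always defines a discrete free product, even if the groups of the factors are not discrete.

Third, we deduce thinness in many further cases (cf.~Corollaries~\ref{cor:third} and~\ref{cor:CI}). For $f=(1-t)^n$ with $n\geq4$, and $g$ a product of cyclotomic polynomials, it suffices that at least a third of the roots of $g$ equal $-1$. It also suffices that $g$ comes from a Calabi--Yau complete intersection of even degrees. The number of examples obtained in dimension $n$ grows faster than any power of $n$.

Playing ping-pong with polyhedral cones is the strategy of \cite{BT}, followed also in \cite{FF,BDN,BN}. What we add is a choice of cones for which the required inclusions can be proved by hand, for all $n$ at once.

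\medskip

{\it Organization.} Section~\ref{secn:groups} fixes conventions for hypergeometric groups. Section~\ref{secn:background} recalls the cyclically symmetric point. Section~\ref{secn:order} sets up a partial order on Laurent polynomials. Section~\ref{secn:cone} proves the main theorem, and Section~\ref{secn:products} proves the product theorem. Section~\ref{secn:examples} contains applications. Section~\ref{secn:proofs} holds the estimates needed when $p\geq n+2$; the Dwork case does not use them.

\section{Hypergeometric groups}\label{secn:groups}
We describe the groups concretely and reduce thinness to a statement about free products.

A {\sl pair of degree $n$} consists of coprime $f,g\in\bbr[t]$ of degree $n$ with $f(0)=g(0)=1$. Let $V$ be the space of real polynomials of degree less than $n$, and let $\eps(N)=N(0)$ for $N\in V$. Let $A$ and $B$ be the operators on $V$ which multiply by $t$ modulo $f$ and modulo $g$. Thus
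\begin{equation}\label{eq:AB}
A^{-1}N=\frac{N-\eps(N)f}{t},\qquad B^{-1}N=\frac{N-\eps(N)g}{t}.
\end{equation}

\begin{defn}
The {\sl hypergeometric group} of the pair is $\Gamma(f,g)=\langle A,B\rangle=\langle T,B\rangle$, where $T=BA^{-1}$.
\end{defn}

If we identify $V$ with $\bbr[t^{\pm1}]/(g)$, then $B$ is multiplication by $t$ and
\begin{equation}\label{eq:T}
TN=N-\eps(N)f .
\end{equation}
Here $\eps$ is evaluated on the representative of degree less than $n$. If $f$ and $g$ have equal leading coefficients, then $\eps(f)=0$ and $T$ is a transvection. If they have opposite leading coefficients, then $\eps(f)=2$ and $T^2=1$.

\begin{thm}[{\cite[Theorems 3.5 and 6.5]{BH}}]\label{thm:BH}\
\begin{enumerate}
\item {\rm(Levelt.)} If $A',B'\in\GL_n(\bbr)$ have the same characteristic polynomials as $A,B$, and $A'-B'$ has rank one, then $(A',B')$ is conjugate to $(A,B)$.
\item If $f=(1-t)^n$ with $n\geq2$ and the roots of $g$ lie on the unit circle, then the Zariski closure of $\Gamma(f,g)$ is $\Sp_n$ for even $n$ and $\Or_n$ for odd $n$.
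\end{enumerate}
\end{thm}

The result behind (2) assumes that the group is primitive and is infinite modulo scalars. Both hold here, since every positive power of $A$ is a single unipotent Jordan block. For the same reason, the real orthogonal group in (2) is $\Or(\frac{n+1}2,\frac{n-1}2)$.

\begin{lem}\label{lem:thin}
In the setting of Theorem~\ref{thm:BH}(2), let $n\geq4$ and $g\in\bbz[t]$. If the image of $\Gamma(f,g)$ in $\PGL(V)$ is a nontrivial free product, then $\Gamma(f,g)$ is thin.
\end{lem}

\begin{proof}
The Zariski closure is almost simple of real rank at least two. A subgroup of finite index in its integer points is a lattice, so it has Kazhdan's property (T). No quotient of such a group is a nontrivial free product \cite{BHV}.
\end{proof}

\section{Background on the orbifold point}\label{secn:background}
We record the properties of $g_{n,p}$ that we need. Let $n\leq p<\infty$ and write
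\[
g=g_{n,p}=\prod_{l=0}^{n-1}\bigl(1+e^{\pi i(2l-n+1)/p}\,t\bigr)=\sum_{a=0}^n\eta_at^a,
\qquad \eta_a=\prod_{l=1}^{a}\frac{\sin\frac{(n+1-l)\pi}{p}}{\sin\frac{l\pi}{p}}\quad(a<n).
\]
We have $\eta_n=1$, and we set $\eta_a=0$ for $a\notin[0,n]$. These are the coefficients of \cite[Section 7]{Fraser}. In particular $g_{n,n}=1+t^n$ and $g_{n,n+1}=1+t+\cdots+t^n$. We also put $g_{n,\infty}=(1+t)^n$.

Throughout the paper,
\[
m=p-n,\qquad z=-t,\qquad s=1+z=1-t,\qquad \sigma=(-1)^{n-1}.
\]
For a polynomial $M$, the symbol $M_a$ always denotes the coefficient of $t^a$, and $M\leq M'$ means that $M_a\leq M'_a$ for all $a$.

\subsection{The symmetric configuration}
In $V=\bbr[t^{\pm1}]/(g)$ we have $z^p=\sigma$. Thus multiplication by $z$ acts on the vectors $1,z,\dots,z^{p-1}$ as the signed cyclic shift. These vectors represent the totally positive fixed point of the cyclic shift on $\Gr(n,p)$. By \cite[Theorem 1.1]{Karp}, or by the Vandermonde formula, a suitably normalized determinant on $V$ satisfies
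\begin{equation}\label{eq:karp}
\det(z^{a_1},\dots,z^{a_n})=\prod_{i<l}\sin\frac{(a_l-a_i)\pi}{p}>0
\qquad\text{for } a_1<\cdots<a_n<a_1+p .
\end{equation}

\begin{defn}
The {\sl box cone} is the set of $M\in V$ such that $0\leq M\leq M_0\,g$.
\end{defn}

\begin{lem}\label{lem:box}
For $0<i<m$, the vector $z^{-i}$ lies in the box cone.
\end{lem}

\begin{proof}
Let $1\leq i\leq m$ and expand $z^{-i}$ in the basis $1,z,\dots,z^{n-1}$. By Cramer's rule and \eqref{eq:karp}, the coefficient of $z^a$ has sign $(-1)^a$. So the representative $M$ of $z^{-i}$ satisfies $M\geq0$. By \eqref{eq:AB}, the representative of $z^{-i-1}$ is $(M_0g-M)/t$. When $i<m$ this is nonnegative too.
\end{proof}

\subsection{Inequalities}
Set $\lambda_j=\frac1n\binom nj$ and $\delta_a=\frac{a+1}{n}\,\eta_{a+1}$.

\begin{lem}\label{lem:ineq}
Suppose that $p\geq n+1$. Then
\begin{enumerate}
\item $\eta_a=\eta_{n-a}$ and $\eta_{a\pm c}\leq\eta_a\eta_c$ for $0\leq a,c\leq n$;
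\item $\eta_a\leq\binom na$, and $\eta_{a+j}\leq\lambda_j\eta_{a+1}$ for $a\geq0$ and $1\leq j\leq n-1$;
\item $\delta_a\leq\eta_a$ for $a\geq0$, and $\delta_{k-c}\leq\binom{n-1}{k}\eta_c$ for $0\leq c\leq k\leq n-1$.
\end{enumerate}
\end{lem}

\begin{proof}
With $\vartheta=\pi/p$, the ratio
\[
\frac{\eta_{a+1}}{\eta_a}=\frac{\sin((n-a)\vartheta)}{\sin((a+1)\vartheta)}
=\sin((n+1)\vartheta)\cot((a+1)\vartheta)-\cos((n+1)\vartheta)
\]
is nonincreasing for $0\leq a<n$. So the positive palindromic sequence $\eta_0,\dots,\eta_n$ is log-concave. This gives (1), and also $\eta_1\eta_{a+j}\leq\eta_j\eta_{a+1}$.

Since $\sin x/x$ decreases on $(0,\pi)$, the ratio is at most $\frac{n-a}{a+1}$ when $n-a\geq a+1$. Thus the palindromic sequence $\eta_a/\binom na$ is nonincreasing up to its middle. Hence $\eta_a\leq\binom na$, and $\eta_j/\eta_1\leq\lambda_j$ for $1\leq j\leq n-1$. This proves (2).

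When $n-a<a+1$ the ratio is at most $1$. So it is always at most $\frac n{a+1}$, which says that $\delta_a\leq\eta_a$. Finally, $\delta_{k-c}\leq\frac{k+1}n\eta_{k+1}\eta_c\leq\binom{n-1}k\eta_c$ by (1) and (2).
\end{proof}

\section{Spline order}\label{secn:order}
Multiplying by $s$ adds to each vector of the symmetric configuration its successor. It plays the role here of the equivariant bridges of \cite{Fraser}. This section studies its powers in the ring $\bbr[z^{\pm1}]$, before reducing modulo $g$. We assume that $m\geq1$.

The {\sl front}, {\sl middle}, and {\sl back} of a Laurent polynomial are the sums of its terms with exponents in $[0,\infty)$, $(-m,0)$, and $(-\infty,-m]$. The {\sl mirror}
\[
\mu(N)(z)=z^{-m}N(z^{-1})
\]
exchanges fronts and backs. The {\sl basic elements} are $s^c$ and $\mu(s^c)$ for $c\geq0$, together with $z^{-i}$ for $0<i<m$. They form a basis of $\bbr[z^{\pm1}]$. We write $N\preceq N'$ if $N'-N$ has nonnegative coordinates in this basis.

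\begin{defn}
For integers $u\leq v$, the {\sl spline} $S_{u,v}$ is $z^us^{v-u}$. It is {\sl central} if $u\leq0$ and $v\geq-m$, and {\sl strictly central} if both inequalities are strict. Its {\sl cost} is
\[
\widehat S_{u,v}=\begin{cases}
S_{u,v}&\text{if $S_{u,v}$ is central},\\
s^{v-u}+s^{v}&\text{if } u>0,\\
\mu(s^{v-u}+s^{-m-u})&\text{if } v<-m.
\end{cases}
\]
\end{defn}

The mirror sends $S_{u,v}$ to $S_{-m-v,-m-u}$ and commutes with taking costs.

\begin{lem}\label{lem:cost}
Central splines are $\succeq0$. If $S_{u,v}$ is strictly central and $u\leq u'\leq v'\leq v$, then $\widehat S_{u',v'}\preceq S_{u,v}$.
\end{lem}

\begin{proof}
If $S_{u,v}$ is strictly central and $u<v$, then both terms on the right of Pascal's rule
\begin{equation}\label{eq:pascal}
S_{u,v}=S_{u,v-1}+S_{u+1,v}
\end{equation}
are central. Every other central spline is basic. The first claim follows by induction on $v-u$.

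Now let $S_{u',v'}\neq S_{u,v}$ be central. Since $m\geq1$, we cannot have both $u'=0$ and $v'=-m$. So one of the two terms in \eqref{eq:pascal} either equals $S_{u',v'}$, or is strictly central with an interval containing $[u',v']$. Induction gives $S_{u',v'}\preceq S_{u,v}$.

If $u'>0$, then $\widehat S_{u',v'}$ is a sum of two distinct basic elements $S_{0,c}$ with $c\leq v$. Each is $\preceq S_{u,v}$ by the previous paragraph, and hence so is their sum. The case $v'<-m$ is the mirror image.
\end{proof}

\begin{defn}
The {\sl spline generators} are the polynomials
\begin{equation}\label{eq:gens}
s^b\quad(0\leq b<n),\qquad\qquad s^b+s^{a+b}\pm z^as^b\quad(a\geq1,\ b\geq0,\ a+b<n).
\end{equation}
Let $\mathcal X_{n,m}\subset\bbr[z^{\pm1}]$ be the convex cone spanned by these, their mirror images, and the monomials $z^{-i}$ with $0<i<m$.
\end{defn}

Any $N\succeq0$ with exponents in $[1-p,n-1]$ lies in $\mathcal X_{n,m}$. Moreover, the generators are chosen so that every spline $S$ with exponents in this range satisfies
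\begin{equation}\label{eq:pay}
\widehat S\pm S\in\mathcal X_{n,m}.
\end{equation}

\begin{prop}\label{prop:spline}
If $Q$ is a spline generator and $0<j<p$, then $z^{-j}(Q(0)s^n\pm Q)\in\mathcal X_{n,m}$.
\end{prop}

\begin{proof}
The spline $D=z^{-j}s^n=S_{-j,n-j}$ is strictly central. For $Q=s^b$ the claim follows from Lemma~\ref{lem:cost} and \eqref{eq:pay}. For the other generators $Q(0)=2$, and $z^{-j}Q$ is a signed sum of
\[
I_1=S_{-j,\,b-j},\qquad I_2=S_{-j,\,a+b-j},\qquad I_3=S_{a-j,\,a+b-j}.
\]
By \eqref{eq:pay}, it suffices to prove that $\widehat I_1+\widehat I_2+\widehat I_3\preceq2D$. There are three cases.

Suppose that $j=1$. Then $I_1$ is central and $D-I_1=s^b+s^{b+1}+\cdots+s^{n-1}$. This is $\succeq\widehat I_3$, because $\widehat I_3$ equals $s^b$ if $a=1$ and $s^b+s^{a+b-1}$ if $a\geq2$. Also $\widehat I_2\preceq D$.

Suppose that $j\geq2$ and $I_2$ is central. Write $D=S_{-j,n-j-1}+S_{1-j,n-j}$. The first term either equals $I_2$ or is strictly central, so it is $\succeq\widehat I_2$. The second term is strictly central, so it is $\succeq\widehat I_3$. Also $\widehat I_1\preceq D$.

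Suppose that $I_2$ is not central, so that $k=j-m$ exceeds $a+b$. Then
\[
\widehat I_1+\widehat I_2+\widehat I_3=\mu(2s^b+s^{a+b}+s^{k-a}+2s^k).
\]
Both $a+b$ and $k-a$ lie strictly between $b$ and $k$, so no coordinate exceeds $2$. On the other hand, $\mu(s^c)\preceq D$ for $0\leq c\leq k$.
\end{proof}

\begin{example}
The quintic has $n=4$ and $m=1$. For $Q=1$ and $j=3$, the proof gives
\[
z^{-3}(s^4\pm1)=3+s+\mu\bigl(2+2s+(1+s^2\pm z^2)\bigr).
\]
\end{example}

\section{Ping-pong at the orbifold point}\label{secn:cone}
We now state the main theorem. Let $f=(1-t)^n=s^n$ and $\Gamma_{n,p}=\Gamma(f,g_{n,p})$.

\begin{thm}\label{thm:main}
Let $3\leq n\leq p\leq\infty$. Then $\Gamma_{n,p}$ is discrete. Its image in $\PGL_n(\bbr)$ is the free product of the cyclic groups generated by $T$ and $B$, namely
\[
\bbz*\bbz/p\ \text{ for even $n$},\qquad\quad \bbz/2*\bbz/p\ \text{ for odd $n$},
\]
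where $\bbz/\infty$ means $\bbz$. In particular, the Dwork group $\Gamma_{n,n+1}$ is thin for every $n\geq4$, and so are $\Gamma_{n,n}$ and $\Gamma_{n,\infty}$.
\end{thm}

The last sentence follows from Lemma~\ref{lem:thin}. The case $p=\infty$ is Example~\ref{eg:infty}, so we assume in this section that $p$ is finite.

\subsection{The cone}
Since $g$ is palindromic, the mirror descends to $V$, also when $m=0$. There we have $\mu(z^a)=\sigma z^{n-a}$ and $\eps(z^n)=\sigma$. It follows that $\eps\circ\mu=\eps$. For $0\leq b<n$ and $1\leq a<n$, put
\[
\zeta_{b,a}=\delta_a\binom{n-1-b}{a}\Big/\binom{n-1}{a}.
\]

\begin{defn}\label{defn:cone}
Let $X\subset V$ be the convex cone spanned by the following polynomials and their mirror images.
\begin{itemize}
\item If $m=0$: the products $sQ$, where $Q$ is a spline generator for the parameter $n-1$.
\item If $m=1$: the spline generators.
\item If $m\geq2$: the spline generators, the elements of the box cone, and the polynomials
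\begin{equation}\label{eq:mixed}
s^b+Z,\qquad 0\leq b<n,\qquad Z=\sum_{a=1}^{n-1}Z_at^a,\qquad 0\leq Z_a\leq\zeta_{b,a}.
\end{equation}
\end{itemize}
\end{defn}

The cone $X$ is polyhedral, and $\eps>0$ on $X\setminus\{0\}$. For $m\geq1$ it contains the image of $\mathcal X_{n,m}$, by Lemma~\ref{lem:box}. For $m=0$ it is the image of $s\,\mathcal X_{n-1,1}$.

\begin{prop}\label{prop:cone}
If $Q\in X$ and $0<j<p$, then $z^{-j}(\eps(Q)f\pm Q)\in X$.
\end{prop}

\begin{proof}
It suffices to treat generators. In $V$ we have
\[
z^{-j}\bigl(\eps(Q)f\pm\mu Q\bigr)=\mu\Bigl(z^{-(p-j)}\bigl(\eps(Q)f\pm\sigma Q\bigr)\Bigr),
\]
so we may ignore the mirror images. Proposition~\ref{prop:spline} handles the spline generators, which settles $m=1$. For $m=0$, apply it with parameters $(n-1,1)$ and multiply by $s$. For $m\geq2$, the other generators are treated in Lemmas~\ref{lem:boxstep} and~\ref{lem:mixedstep}.
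\end{proof}

Adding the two choices of sign shows that $z^{-j}f\in X$ for $0<j<p$.

\subsection{Proof of Theorem~\ref{thm:main}}
Let $Y\subset\bbp(V)$ be the image of $X\setminus\{0\}$, a closed set. Let $\rho\in\PGL(V)$ be the class of $B$. It is also the class of multiplication by $z$, and it has order $p$.

By \eqref{eq:T}, each nontrivial power of $T$ sends $Q$ to $Q-e\,\eps(Q)f$ for some integer $e\neq0$. Up to sign this is $(|e|-1)\eps(Q)f+(\eps(Q)f\pm Q)$. So Proposition~\ref{prop:cone} gives
\begin{equation}\label{eq:pingpong}
\rho^{j}T^eY\subset Y\qquad\text{whenever $\rho^j\neq1$ and $T^e\neq1$.}
\end{equation}
We also have $\rho Y\neq Y$. Indeed, $s\in X$, whereas $\eps(zs)=0$ because $n\geq3$.

An element of the abstract free product $\langle T\rangle*\langle\rho\rangle$ outside $\langle\rho\rangle$ can be written as
\[
\gamma=\rho^{c}\,T^{e_r}\rho^{j_{r-1}}\cdots\rho^{j_1}T^{e_1}\rho^{-d},
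\]
where $r\geq1$ and all the $T^{e_i}$ and $\rho^{j_i}$ are nontrivial. By \eqref{eq:pingpong}, it maps $\rho^dY$ into $\rho^lY$ for every $l\not\equiv c\pmod p$. Since $p\geq3$, we may take $l$ to be $d+1$ or $d-1$.

Suppose that a sequence of such elements, possibly constant, converges to the identity in $\PGL(V)$. Passing to a subsequence, we may fix $d$ and $l$ modulo $p$. In the limit we get $Y\subset\rho^{\pm1}Y$. As $\rho$ has finite order, this forces $\rho Y=Y$, a contradiction. So the free product embeds in $\PGL(V)$ with discrete image. Since $A$ and $B$ have determinant $\pm1$, the group $\Gamma_{n,p}$ is discrete as well.\qed

\section{Products of convex pairs}\label{secn:products}
We turn to pairs which factor. For any pair $(f,g)$, set
\[
\opa=A^{-1},\qquad \opb=-B^{-1},\qquad u=(g-f)/t .
\]
By \eqref{eq:AB}, $\opa+\opb$ is the rank one operator $u\eps\colon N\mapsto\eps(N)u$.

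\begin{defn}
The pair $(f,g)$ is {\sl convex} if $f$ and $g$ have opposite leading coefficients, and the group $\langle\opa,\opb\rangle$ preserves a nonempty open convex cone $K\subset V$ with $0\notin K$.
\end{defn}

In this case $(\opa+\opb)K\subset K$. So after replacing $K$ by $-K$ if necessary, we have $\eps>0$ on $K$ and $u\in K$.

\begin{thm}\label{thm:product}
Let $(f_1,g_1),\dots,(f_r,g_r)$ be convex pairs with $r\geq2$, and suppose that $f=\prod f_i$ and $g=\prod g_i$ are coprime. Then $\Gamma(f,g)$ is discrete and injects into $\PGL(V)$. It is the free product $\langle T\rangle*\langle B\rangle$, which is $\bbz*\bbz$ for even $r$ and $\bbz/2*\bbz$ for odd $r$.
\end{thm}

\subsection{Some convex pairs}
\begin{prop}\label{prop:convex}
The following pairs are convex:
\begin{enumerate}
\item $(1-t,\ 1+t)$;
\item $\bigl((1-t)(1-2t\cos\alpha+t^2),\ (1+t)(1-2t\cos\beta+t^2)\bigr)$ for $0\leq\alpha<\beta\leq\pi$;
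\item $((1-t)^n,\ g_{n,p})$ for odd $n\geq3$ and $n\leq p<\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
In (1), both $\opa$ and $\opb$ are the identity of $\bbr$.

For (2) we use point reflections in hyperbolic space, as in \cite{FMS}. Let $\opa'\in\mathrm{SO}_0(1,2)$ be a rotation of the hyperbolic plane through the angle $\alpha$, or a parabolic if $\alpha=0$. Its displacement function takes every positive value. So there is a future unit vector $x$ with $\langle x,\opa'x\rangle=1+\cos\alpha-\cos\beta$. Let $\opb'=\opa'\iota$, where $\iota(y)=2\langle x,y\rangle x-y$. Then $\opb'\in\mathrm{SO}_0(1,2)$ has trace $1-2\cos\beta$, so its eigenvalues are $1$ and $-e^{\pm i\beta}$. Also $(\opa')^{-1}+(\opb')^{-1}$ has rank one. By Theorem~\ref{thm:BH}(1), $(\opa',\opb')$ is conjugate to $(\opa,\opb)$. The future cone gives $K$.

In (3), the group $\langle\opa,\opb\rangle$ is generated by multiplication by $z$, of order $p$, and by the involution $-T$. The latter fixes $f$ and preserves $\eps$. By Proposition~\ref{prop:cone}, the orbit of $f$ lies in $\{f\}\cup X\cup(-T)X$, so $\eps$ is positive on it. The orbit spans $V$, since $f$ is invertible modulo $g$. We take $K$ to be the interior of the convex cone spanned by this orbit.
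\end{proof}

\subsection{Proof of Theorem~\ref{thm:product}}
We use subscripts for the data of the factors. Identify $\bigoplus V_i$ with $V$ by
\[
(x_1,\dots,x_r)\longmapsto\sum_i x_i\,g_1\cdots g_{i-1}f_{i+1}\cdots f_r .
\]
This is the series connection of linear systems theory. It is an isomorphism: if the sum vanishes, then $g_1$ divides $x_1$ by coprimality, so $x_1=0$, and we continue inductively. We have $\eps(x)=\sum\eps_i(x_i)$. Telescoping the differences $g_1\cdots g_i-f_1\cdots f_i$ gives $u=(u_1,\dots,u_r)$ and
\begin{equation}\label{eq:series}
(\opa x)_l=\opa_lx_l+u_l\sum_{i>l}\eps_i(x_i),\qquad
(\opb x)_l=\opb_lx_l+u_l\sum_{i<l}\eps_i(x_i).
\end{equation}

The vector $\bar u_l=f_l+g_l\in V_l$ satisfies $\opa_l\bar u_l=\opb_l\bar u_l=u_l$ and $\eps_l(\bar u_l)=2$. In particular $\bar u_l\in K_l$, and $\opa_l^{-1}\opb_l=\bar u_l\eps_l-1$ preserves $\eps_l$. So we may define $\bar\eps_l=\eps_l\opa_l^{-1}=\eps_l\opb_l^{-1}$, and then $\opa_l^{-1}+\opb_l^{-1}=\bar u_l\bar\eps_l$. Solving the triangular systems \eqref{eq:series}, we get
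\begin{equation}\label{eq:inverse}
(\opa^{-1}x)_l=\opa_l^{-1}x_l+\bar u_l\sum_{i>l}(-1)^{i-l}\bar\eps_i(x_i),\quad
(\opb^{-1}x)_l=\opb_l^{-1}x_l+\bar u_l\sum_{i<l}(-1)^{i-l}\bar\eps_i(x_i).
\end{equation}
Let $J$ act on $V_l$ by $(-1)^l$. Then $J\opa^{-1}J$ and $J\opb^{-1}J$ again have the form \eqref{eq:series}. They are built from the data $(\opa_l^{-1},\opb_l^{-1},\bar u_l,\bar\eps_l)$, which satisfy the same identities and positivity conditions as the original data.

Let $K=\prod K_l$, and let $P$ and $\bar P$ be the images of $K$ and $JK$ in $\bbp(V)$. These open sets are disjoint, since $\eps_1(x_1)\eps_2(x_2)$ is positive on $P$ and negative on $\bar P$. By \eqref{eq:series}, $\opa$ and $\opb$ map $K$ into itself. Likewise $\opb^{-1}\bar P\subset\bar P$.

Let $\tau=\opa^{-1}\opb=-T^{-1}$. We claim that
\begin{equation}\label{eq:claim}
\tau^eP\subset\bar P\quad\text{and}\quad\opb\tau^eP\subset P\qquad\text{whenever }\tau^e\neq\pm1 .
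\end{equation}
We have $\tau=w\eps-1$, where $w=\opa^{-1}u$ has components $(-1)^{r-l}\bar u_l$ by \eqref{eq:inverse}. Thus $\eps(w)$ is $0$ for even $r$ and $2$ for odd $r$. In the odd case $\tau^2=1$, and we may take $e=1$. In both cases $\tau^e=\pm(e\,w\eps-1)$. Up to a global sign, the $l$th component of $\tau^ex$ is therefore
\[
(-1)^{l}\bigl(|e|\,\eps(x)\bar u_l\pm x_l\bigr).
\]
For $x\in K$ the vector in parentheses lies in $K_l$, because $\eps(x)\geq\eps_l(x_l)$ and $\eps_l(x_l)\bar u_l-x_l=\opa_l^{-1}\opb_lx_l$. This proves the first inclusion. For the second, note that $\opb w=(\eps(w)-1)u$. So $\opb\tau=\opa$ when $r$ is odd, and $\opb\tau^e=\pm(e\,\opa+(e+1)\opb)$ when $r$ is even. These operators map $K$ into $K$ or $-K$, which proves \eqref{eq:claim}.

Now apply \eqref{eq:claim} to $J\opa^{-1}J$ and $J\opb^{-1}J$. Since $\opa\opb^{-1}=\opb\tau^{-1}\opb^{-1}$, the result is that $\tau^e\opb^{-1}\bar P\subset\opb^{-1}P\cap\bar P$. Put
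\[
Y=P\cup\opb^{-1}\bar P,\qquad O=\bar P\cap\opb^{-1}P .
\]
These open sets are disjoint, and we have shown that
\[
\tau^eY\subset O\ \ (\tau^e\neq\pm1),\qquad \opb^jO\subset P\ \ (j>0),\qquad \opb^{j}O\subset\opb^{-1}\bar P\subset\bar P\ \ (j<0).
\]
Consider a nontrivial reduced word in the classes of $\tau$ and $\opb$. If it begins and ends with powers of $\tau$, it maps $Y$ into $O$. If it begins and ends with powers of $\opb$, it maps $O$ into $Y$. Otherwise, it or its inverse maps $Y$ into one of the two disjoint pieces of $Y$. In every case the word moves one of the three nonempty open sets $O$, $P$, $\opb^{-1}\bar P$ completely off itself. So these words stay outside a fixed neighborhood of the identity in $\PGL(V)$, and the theorem follows.\qed

\section{Applications and examples}\label{secn:examples}
We combine the convex pairs of Proposition~\ref{prop:convex} in several ways.

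\begin{example}[$p=\infty$]\label{eg:infty}
The product of $n$ copies of $(1-t,1+t)$ defines $\Gamma_{n,\infty}$. So Theorem~\ref{thm:product} supplies the remaining case of Theorem~\ref{thm:main}. Here $\opa$ is unitriangular with all entries above the diagonal equal to $2$, and $\opb$ is its transpose. For $n=2$ this is Sanov's free group.
\end{example}

\begin{cor}\label{cor:third}
Let $(f,g)$ be a pair of degree $n\geq4$ with all roots on the unit circle, and with $f(-1)\neq0\neq g(1)$. Suppose that $fg$ has at most $2n/3$ nonreal roots, counted with multiplicity. Then $\Gamma(f,g)$ is discrete, and is isomorphic to $\bbz*\bbz$ for even $n$ and to $\bbz/2*\bbz$ for odd $n$.

In particular, $\Gamma((1-t)^n,g)$ is thin whenever $n\geq4$ and $g$ is a product of cyclotomic polynomials, with $g(1)\neq0$, having $-1$ as a root of multiplicity at least $n/3$.
\end{cor}

\begin{proof}
Let $d\leq n/3$ be the number of conjugate pairs of nonreal roots of $fg$. For each such pair of roots of $f$, take the factor in Proposition~\ref{prop:convex}(2) with $\beta=\pi$. For each such pair of roots of $g$, take the factor with $\alpha=0$. Add $n-3d$ copies of $(1-t,1+t)$. This expresses $(f,g)$ as a product of $n-2d\geq n/3>1$ convex pairs. Now apply Theorem~\ref{thm:product} and Lemma~\ref{lem:thin}.
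\end{proof}

Consider a Calabi--Yau complete intersection of degrees $d_1,\dots,d_k\geq2$ in projective space. It has dimension $n-1$, where $n=\sum(d_i-1)$. The Picard--Fuchs equation of its mirror family is hypergeometric, with
\[
f=(1-t)^n,\qquad g=\prod_i(1+t+\cdots+t^{d_i-1}).
\]

\begin{cor}\label{cor:CI}
For $n\geq4$, this monodromy group is thin if all the $d_i$ are even. More generally, it is thin if the number of $d_i$ equal to $2$ is at least $\sum_{d_i\text{\rm\ odd}}(d_i-1)/2$.
\end{cor}

\begin{proof}
Each even degree contributes a convex pair of type (1) or (3) in Proposition~\ref{prop:convex}. Each odd degree $d_i$ contributes $(d_i-1)/2$ real quadratic factors of $g$. We combine each of these with one quadric to form a pair of type (2) with $\alpha=0$. If there are at least two convex factors, apply Theorem~\ref{thm:product} and Lemma~\ref{lem:thin}. If there is only one, it has degree at least $4$, so the group is a Dwork group and Theorem~\ref{thm:main} applies.
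\end{proof}

Some condition on the odd degrees is necessary, since the group for two cubics in $\bbp^5$ is arithmetic \cite{Singh}.

\begin{example}[$n=4$ and $n=6$]
Let $f=(1-t)^n$, and write $\Phi_d$ for the $d$th cyclotomic polynomial. For $n=4$, our results give thinness when $g$ is one of
\[
\Phi_5,\quad\Phi_8,\quad\Phi_2^4,\quad\Phi_2^2\Phi_3,\quad\Phi_2^2\Phi_4,\quad\Phi_2^2\Phi_6 .
\]
These are six of the seven cases in \cite{BT}. The seventh is $\Phi_{12}$, so our criteria are not a classification. For $n=6$ they cover $\Phi_7$, $1+t^6$, and the fourteen multiples of $\Phi_2^2$. This should be compared with the seventeen thin cases with $f=(1-t)^6$ found in \cite{BDN}.
\end{example}

\section{Remaining proofs}\label{secn:proofs}
We complete the proof of Proposition~\ref{prop:cone} when $m\geq2$. Fronts, middles, and backs are taken in $\bbr[z^{\pm1}]$, while membership in $X$ refers to images in $V$.

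Write $D_j=z^{-j}s^n$. For $1\leq j\leq n$, its front is
\begin{equation}\label{eq:front}
F_j=\sum_{c=0}^{n-j}\binom{n-1-c}{j-1}s^c,
\end{equation}
by the identity $\sum_c\binom{n-1-c}{j-1}\binom ca=\binom n{a+j}$. Put $g^\flat=(g-1)/t$, so that $z^{-1}=g^\flat$ in $V$. Summing binomial coefficients gives
\begin{equation}\label{eq:zetasum}
\sum_{c=b}^{n-1}\zeta_{c,a}=\eta_{a+1}\binom{n-b}{a+1}\Big/\binom n{a+1}.
\end{equation}

\subsection{The box cone}
\begin{lem}\label{lem:front}
Let $1\leq j\leq n-1$ and $0\leq M\leq\lambda_jg^\flat$. Then $F_j+M$ and $F_j-M+\lambda_jz^{-1}$ lie in $X$.
\end{lem}

\begin{proof}
Both $\binom{n-1-c}{j-1}$ and $\zeta_{c,a}$ are nonincreasing in $c$. Their sums over $0\leq c<n$ are $\binom nj$ and $\eta_{a+1}$. By Chebyshev's sum inequality,
\[
\sum_c\binom{n-1-c}{j-1}\zeta_{c,a}\geq\lambda_j\eta_{a+1}\geq M_a\qquad(1\leq a<n).
\]
So the nonconstant terms of $M$ can be distributed among the terms of \eqref{eq:front} to form generators \eqref{eq:mixed}. The constant term is a nonnegative multiple of the generator $1$. Hence $F_j+M\in X$. For the second claim, replace $M$ by $\lambda_jg^\flat-M$.
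\end{proof}

\begin{lem}\label{lem:boxstep}
If $0\leq Q\leq g$ and $0<j<p$, then $D_j\pm z^{-j}Q\in X$.
\end{lem}

\begin{proof}
Let $R=\pm z^{-j}Q$. Its coefficients with respect to powers of $z$ alternate in sign. The coefficient of $z^{a-j}$ in $D_j+R$ is at least $\binom na-\eta_a\geq0$. So the middle of $D_j+R$ lies in $X$ by Lemma~\ref{lem:box}.

The front of $D_j+R$ is $0$ if $j>n$, and is $1\pm Q_n\geq0$ if $j=n$. If $j<n$, it is $F_j\pm M$ with $M=\sum_{a\geq0}Q_{a+j}t^a$, and $M\leq\lambda_jg^\flat$ by Lemma~\ref{lem:ineq}(2). When the sign is plus, the front lies in $X$ by Lemma~\ref{lem:front}. When it is minus, the same lemma applies once we borrow $\lambda_jz^{-1}$ from the middle. In that case the coefficient of $z^{-1}$ in $R$ is nonnegative. Moreover $\lambda_j\leq\frac1j\binom n{j-1}$, so we borrow at most a fraction $1/j$ of the coefficient of $z^{-1}$ in $D_j$.

The mirror image of $D_j+R$ has the same form, with $j$ replaced by $j'=p-j$ and the coefficients of $Q$ reversed. So the back is handled in the same way. It may borrow from $z^{1-m}$, but only when $j'<n$.

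The front and back borrow from the same monomial only if $m=2$. Then $j+j'=n+2$ with $j,j'<n$, so $j,j'\geq3$. The total fraction borrowed is at most $2/3$. Thus the middle coefficients remain nonnegative in all cases.
\end{proof}

\subsection{The generators \texorpdfstring{\eqref{eq:mixed}}{with an error term}}
\begin{lem}\label{lem:mixedstep}
If $Q=s^b+Z$ is as in \eqref{eq:mixed} and $0<j<p$, then $D_j\pm z^{-j}Q\in X$.
\end{lem}

\begin{proof}
We use repeatedly that $\binom xy\leq\frac x{x'}\binom{x'}y$ for integers $0\leq x\leq x'$ and $x',y\geq1$. Put $\theta=\frac{n-1-b}{n-1}$. Then
\begin{equation}\label{eq:Zbound}
Z_a\leq\theta\,\delta_a\leq\theta\,\eta_a
\end{equation}
by Lemma~\ref{lem:ineq}(3). If $b=0$, then $0\leq Q\leq g$ and Lemma~\ref{lem:boxstep} applies. So assume $b\geq1$.

Suppose first that $j=1$. For the plus sign, add $z^{-1}s^b\succeq0$ to $D_1+z^{-1}Z\in X$. For the minus sign,
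\[
D_1-z^{-1}Q=\sum_{c=b}^{n-1}s^c+\sum_{a\geq0}Z_{a+1}t^a .
\]
For $1\leq a\leq n-2$ we have $\delta_{a+1}\leq\eta_{a+1}$ and
$\binom{n-1-b}{a+1}/\binom{n-1}{a+1}\leq\binom{n-b}{a+1}/\binom n{a+1}$.
So \eqref{eq:zetasum} gives $Z_{a+1}\leq\sum_{c\geq b}\zeta_{c,a}$. Hence the right side is a nonnegative combination of generators \eqref{eq:mixed}.

Now let $j\geq2$. Put $S=z^{-j}s^b$ and $D'=D_j-\widehat S$, so that $D'\succeq0$ by Lemma~\ref{lem:cost}. By \eqref{eq:pay}, it suffices to show that $D'+R\in X$, where $R=\pm z^{-j}Z$. The cost $\widehat S$ has the same front and middle as $S$. Using \eqref{eq:front} with $b$ in place of $n$, we find:
\begin{itemize}
\item the front of $D'$ is $\succeq\theta F_j$ when $j\leq n$, since $\binom{b-1-c}{j-1}\leq(1-\theta)\binom{n-1-c}{j-1}$ for $0\leq c\leq b-j$;
\item a middle monomial $z^{a-j}$ with $a\geq1$ has coefficient $\binom na-\binom ba\geq\theta\binom na$ in $D'$.
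\end{itemize}
Since $0\leq Z\leq\theta g$ and $Z_0=0$, the front and middle of $R$ are absorbed as in Lemma~\ref{lem:boxstep}, with all quantities multiplied by $\theta$.

The back of $R$ vanishes unless $k=j-m$ is positive. In that case $1\leq k\leq n-1$, and $j'=p-j$ equals $n-k$. By the mirror image of \eqref{eq:front}, the coordinate of $\mu(1)$ in $D_j$ is $\binom{n-1}k$. In $\widehat S$ it is $\binom{b-1}k$; this includes the case $1\leq b\leq k$, where it is zero. So its coordinate in $D'$ is at least
\[
\kappa=\theta\binom{n-1}k .
\]
The back of $R$ is $\pm\mu(M)$, where $M=\sum_{c\geq0}Z_{k-c}t^c$. By \eqref{eq:Zbound} and Lemma~\ref{lem:ineq},
\[
0\leq M\leq\kappa\,g\qquad\text{and}\qquad M\leq\theta\lambda_{j'}\,g^\flat .
\]
Therefore $\kappa+M$ lies in the box cone. So does $\kappa-M+\theta\lambda_{j'}g^\flat$: its constant term is at least $\theta\lambda_{j'}\eta_1$, and for $c\geq1$ its coefficient of $t^c$ lies between $0$ and $\theta\lambda_{j'}\eta_1\eta_c$.

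Thus the back of $R$ is absorbed by $\kappa\,\mu(1)$, after borrowing $\theta\lambda_{j'}z^{1-m}$ when the sign is minus. The amounts borrowed are $\theta$ times those in Lemma~\ref{lem:boxstep}, so the middle coefficients again remain nonnegative. What is left is $\succeq0$ and lies in $X$.
\end{proof}

\end{document}
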